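\documentclass{amsart}

\usepackage{amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Bor}{\mathrm{Bor}}
\newcommand{\rp}{\operatorname{Re}}
\newcommand{\ip}{\operatorname{Im}}

\begin{document}
\title[The Weak Hedetniemi Property]
{On the Graphs with the Weak Hedetniemi Property and
the Multiplicativity of Kneser Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak form of Hedetniemi's conjecture is settled for every target graph: a finite graph
receives homomorphisms from products of two graphs of arbitrarily large chromatic number if and
only if the $2$-sphere maps antipodally into its box complex. It follows that the Kneser graph
$K(m,k)$ is multiplicative exactly when $m\leq 2k+1$.
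\end{abstract}

\maketitle

\section{Basic Notions and Terminology}

In \cite{He} Hedetniemi conjectured that the chromatic number of a product $G\times H$ of graphs
is the smaller of the chromatic numbers of its factors. H\"aggkvist, Hell, Miller and Neumann Lara
studied this in \cite{HHMN} as part of a wider problem, that of determining the
\emph{multiplicative} graphs: those $K$ for which a homomorphism $G\times H\rightarrow K$ can exist
only if $G\rightarrow K$ or $H\rightarrow K$. Multiplicativity was established for the triangle by
El-Zahar and Sauer in \cite{ES}, for all cycles in \cite{HHMN}, for the circular cliques of ratio
less than $4$ by Tardif in \cite{T}, and for graphs without $4$-cycles by Wrochna in \cite{W1}
(see \cite{TW} for extensions). In the other direction, Tardif and Zhu showed in \cite{TZ} that
certain Kneser graphs are not multiplicative, and the conjecture itself was disproved by Shitov in
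\cite{Sh} (see \cite{Z2} for a survey). A weak form of the conjecture, going back to Poljak and
R\"odl \cite{PR}, asserted that $\chi(G\times H)$ must at least be large when both $\chi(G)$ and
$\chi(H)$ are. It was recently refuted by Raanes in \cite{R}, where $4$-chromatic products with
factors of arbitrarily large chromatic number are obtained.

Like the original conjecture, the weak form makes sense for each target separately. Let us say
that a graph $K$ has the \emph{weak Hedetniemi property} if there is an integer $n$ such that
$G\times H\rightarrow K$ implies $\min\{\chi(G),\chi(H)\}\leq n$. Every multiplicative graph has
this property, with $n=\chi(K)$. By the theorem of El-Zahar and Sauer all $3$-colourable graphs have
it, and by that of Raanes no graph containing $K_4$ has it. These results say nothing about the
other graphs of chromatic number at least $4$, e.g. the wheel with five spokes, the Gr\"otzsch graph,
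or the Kneser graphs $K(2k+2,k)$ with $k\geq 2$. In this paper we determine all the graphs with the
weak Hedetniemi property (Theorem 3). The answer is topological: they are the graphs whose box
complex has coindex at most $1$. As a consequence we determine which Kneser graphs are multiplicative
(Theorem 4), and we solve the problem of Poljak and R\"odl for $k$-fold colourings, for every $k$
(Theorem 5). The particular case $K=K_4$ of our results is the theorem of Raanes. No novelty is claimed
for that case, or for any ingredient that our construction may share with \cite{R}; the proofs below
do not depend on \cite{R}.

The construction can be phrased in terminology from the work of Couceiro and Foldes \cite{CF} on
Pippenger's relational constraints \cite{P}. A function between two different sets, which may be
infinite, carries a relation on the first into a relation on the second, and it keeps doing so when
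both relations are replaced by conjunctive minors, even with infinitely many conjuncts and
existential quantifiers. In our case the first set is the vertex set of a product, the second is the
$3$-sphere, and the minors are formed on the lattice $\ZZ^2$. The resulting relations on the sphere
do not depend on the chromatic numbers that we wish to reach, so they can be coloured once and for
all. This is done in Section 2. In Section 3 a classical map of Conner and Floyd \cite{CoF} supplies
functions satisfying the constraints, and in Section 4 we show that the targets so obtained are the
only possible ones.

Graphs and digraphs are finite and have no loops, apart from two auxiliary infinite graphs, the
Borsuk graph and the window graph, defined below. A \emph{homomorphism} is a map on vertices that
preserves adjacency, and $G\rightarrow K$ means that there is one from $G$ to $K$. The \emph{product}
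$G\times H$ has vertex set $V(G)\times V(H)$, two pairs being adjacent when they are adjacent in each
coordinate. The chromatic number of a digraph is that of its underlying graph, and its walks always
follow the direction of the arcs.

We write $\Sp^d$ for the unit sphere of $\RR^{d+1}$, and we regard $\Sp^{2m-1}$ as the unit sphere of
$\CC^m$. Distances are Euclidean, and $\ii$ is the imaginary unit. For $0<\eta<1$, the
\emph{Borsuk graph} $\Bor(\eta)$ has vertex set $\Sp^2$, and $w$ is adjacent to $w'$ when
$|w+w'|<\eta$.

From \cite{CF} we need only the following notions, and only for functions of one variable.
A \emph{relation} on a set $A$, with finite index set $I$, is a set of maps $I\rightarrow A$.
An \emph{$A$-to-$B$ constraint} is a pair $(R,S)$ consisting of a relation on $A$, the
\emph{antecedent}, and a relation on $B$ with the same index set, the \emph{consequent}.
A function $\varphi:A\rightarrow B$ \emph{satisfies} $(R,S)$ if $\varphi\circ{\bf a}\in S$ for all
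${\bf a}\in R$.

Let $L$ be a possibly infinite set containing $I$, and let $(R_j,S_j)_{j\in J}$ be a family of binary
constraints, the $j$-th of which is attached to a pair $(v_j,v'_j)$ of elements of $L$. Let $R$ consist
of the restrictions to $I$ of those maps ${\bf a}:L\rightarrow A$ for which
$({\bf a}(v_j),{\bf a}(v'_j))\in R_j$ for all $j$, and let $S$ be obtained in the same way from the
$S_j$. Then $(R,S)$ is called a \emph{tight conjunctive minor} of the family, and the elements of
$L\setminus I$ are its \emph{indeterminates}. A function $\varphi$ that satisfies every $(R_j,S_j)$
also satisfies $(R,S)$, because if ${\bf a}$ witnesses membership in $R$ then $\varphi\circ{\bf a}$
witnesses membership in $S$. This is a case of Lemma 1 of \cite{CF}.

\section{Consequents Coloured by Points of the Sphere}

For an odd integer $p\geq 3$ let
\begin{displaymath}
\zeta_p=-e^{\pi\ii/p}.
\end{displaymath}
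This is a primitive $p$-th root of unity, and it is close to $-1$ when $p$ is large.
Given odd integers $p,q\geq 3$, consider the commuting isometries of $\Sp^3$
\begin{displaymath}
T_1(z_1,z_2)=(\zeta_pz_1,z_2)\qquad\textrm{ and }\qquad T_2(z_1,z_2)=(z_1,\zeta_qz_2).
\end{displaymath}
Given also $\delta>0$, define two binary relations on $\Sp^3$ by
\begin{displaymath}
S_1=\{(z,z'):|z'-T_1z|\leq\delta\}\qquad\textrm{ and }\qquad S_2=\{(z,z'):|z'-T_2z|\leq\delta\}.
\end{displaymath}
An \emph{array} is a map $\alpha:\ZZ^2\rightarrow\Sp^3$ such that, for all integers $i$ and $j$,
\begin{displaymath}
(\alpha(i,j),\alpha(i+1,j))\in S_1\qquad\textrm{ and }\qquad(\alpha(i,j),\alpha(i,j+1))\in S_2.
\end{displaymath}
Since $T_1$ and $T_2$ are isometries, induction on $|a|+|b|$ gives
\begin{equation}\label{drift}
|\alpha(v+(a,b))-T_1^aT_2^b\alpha(v)|\leq(|a|+|b|)\delta
\end{equation}
for all $v\in\ZZ^2$ and all integers $a$ and $b$.

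Two points of $\ZZ^2$ are \emph{diagonal neighbours} if their difference is one of the four vectors
$(\pm1,\pm1)$. Let $\ell$ be a positive integer and $\Lambda=\{-\ell,\ldots,\ell\}^2$. The
\emph{window} of an array $\alpha$ at $v$ is the map $u\mapsto\alpha(v+u)$ from $\Lambda$ to $\Sp^3$.
The \emph{window graph} $W(p,q,\delta,\ell)$ has all windows of all arrays as its vertices, and two
of them are adjacent if they are the windows of one and the same array at two diagonal neighbours.
Decreasing $\delta$ replaces this graph by a subgraph. That it has no loops, for the parameters we
use, is part of the following theorem.

\begin{theorem}
Let $0<\eta<1$. There is an integer $p_0$ such that, for all odd $p,q\geq p_0$ and all
$\ell\geq\max\{p,q\}$, there is a $\delta>0$ with
\begin{displaymath}
W(p,q,\delta,\ell)\rightarrow\Bor(\eta).
\end{displaymath}
\end{theorem}

\begin{proof}
The values of an array at diagonal neighbours are nearly antipodal, so an odd continuous map
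$\Sp^3\rightarrow\Sp^2$ would finish the proof. By the Borsuk--Ulam theorem there is none. We shall
use instead two odd maps that are defined on part of $\Sp^3$, and let the window choose between them.

Let $z^*=(1/\sqrt2,1/\sqrt2)\in\Sp^3$, and let $U$ be the union of the two disjoint open balls of
$\Sp^3$ with radius $1/4$ and centres $z^*$ and $-z^*$. For $z=(z_1,z_2)\in\Sp^3$ put
\begin{displaymath}
\psi(z)=\max\{0,\tfrac14-|z-z^*|\}-\max\{0,\tfrac14-|z+z^*|\},\qquad\rho(z)=|z_1|-|z_2|.
\end{displaymath}
The function $\psi$ is odd and vanishes outside $U$. The function $\rho$ is even, it is invariant
under $T_1$ and $T_2$, and $|\rho(z)-\rho(z')|\leq2|z-z'|$. For each sign $\sigma\in\{1,-1\}$ define
an odd continuous map $P_\sigma:\Sp^3\rightarrow\RR^3$ by
\begin{displaymath}
P_\sigma(z)=(\ip z_1,\ \ip z_2,\ \rp z_1-\rp z_2+\sigma\psi(z)).
\end{displaymath}

\emph{Claim 1.} If $P_\sigma(z)=0$, then $z\in U$ and $\sigma\rho(z)<0$.

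{\sl Proof of Claim 1.} The coordinates of $z$ are real, and $z_1-z_2=-\sigma\psi(z)$. If $z$ were
outside $U$, we would get $z_1=z_2$, so $z=\pm z^*\in U$, which is absurd. Hence $z\in U$. Replacing
$z$ by $-z$ if necessary, we may suppose that $|z-z^*|<1/4$. Then $z_1$, $z_2$ and $\psi(z)$ are
positive, and $\sigma\rho(z)=\sigma(z_1-z_2)=-\psi(z)<0$. This proves Claim 1.

The zero sets of $P_1$ and $P_{-1}$ are compact, so there is a $\mu>0$ such that
$\sigma\rho(z)<-\mu$ whenever $P_\sigma(z)=0$. Thus $P_\sigma$ has no zero on the compact set
\begin{displaymath}
C_\sigma=(\Sp^3\setminus U)\cup\{z\in\Sp^3:\sigma\rho(z)\geq-\mu\},
\end{displaymath}
which is invariant under $z\mapsto-z$. Let $Q_\sigma=P_\sigma/|P_\sigma|$. This is an odd continuous map
$C_\sigma\rightarrow\Sp^2$, and $Q_1$ agrees with $Q_{-1}$ outside $U$. By uniform continuity there is
a $\lambda>0$ such that, for both signs $\sigma$,
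\begin{equation}\label{modulus}
z,z'\in C_\sigma\ \textrm{ and }\ |z+z'|\leq\lambda\quad\textrm{ imply }\quad
|Q_\sigma(z)+Q_\sigma(z')|<\eta.
\end{equation}
Choose an integer $p_0\geq\max\{16,2\pi/\lambda\}$. Given odd $p,q\geq p_0$ and
$\ell\geq\max\{p,q\}$, put
\begin{displaymath}
\delta=\min\Big\{\frac{\lambda}{4},\ \frac{\mu}{p+q},\ \frac{1}{10(p+q)}\Big\}.
\end{displaymath}

Let $\alpha$ be an array. Call $v\in\ZZ^2$ \emph{critical} if $\alpha(v)\in U$. A \emph{cluster} is
a connected component of the set of critical points, where diagonal neighbours count as adjacent.

\emph{Claim 2.} If $v$ and $v+(a,b)$ lie in the same cluster, then $|a|<(p-1)/2$ and $|b|<(q-1)/2$.

{\sl Proof of Claim 2.} Suppose not. Follow a path in the cluster, starting at $v$, and stop the
first time that one of the two inequalities fails. We reach a critical point $v'=v+(a,b)$ with
$|a|\leq(p-1)/2$ and $|b|\leq(q-1)/2$, and with equality in at least one place. The two cases being
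symmetric, assume that $|a|=(p-1)/2$. Then $\zeta_p^a=\pm e^{\pi\ii a/p}$ is within
$\pi/(2p)\leq1/10$ of $\ii$ or of $-\ii$. Let $z=\alpha(v)$ and $z'=\alpha(v')$. By (\ref{drift}),
$z'_1$ is within $1/10$ of $\zeta_p^az_1$, hence within $1/5$ of $\ii z_1$ or of $-\ii z_1$.
Since $z\in U$, it follows that
\begin{displaymath}
|\ip z'_1|\geq|\rp z_1|-\frac15>\frac1{\sqrt2}-\frac14-\frac15>\frac14.
\end{displaymath}
This contradicts $z'\in U$, and Claim 2 is proved.

By Claim 2, (\ref{drift}) and the invariance of $\rho$, two values of $\rho\circ\alpha$ on the same
cluster differ by at most $(p+q)\delta\leq\mu$. Give a cluster the sign $1$ if
$\rho(\alpha(v))\geq0$ for at least one of its points $v$, and the sign $-1$ otherwise. In either
case, if $\sigma$ is the sign of the cluster, then $\sigma\rho(\alpha(v))\geq-\mu$, and so
$\alpha(v)\in C_\sigma$, for all its points $v$. We may therefore define
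\begin{displaymath}
\Phi(v)=Q_\sigma(\alpha(v)),
\end{displaymath}
where $\sigma$ is the sign of the cluster of $v$ if $v$ is critical. If $v$ is not critical, both
signs are allowed, and they give the same value.

By Claim 2 the cluster of a critical point $v$ lies inside $v+\Lambda$, so it is the component of $v$
among the critical points of $v+\Lambda$. Consequently $\Phi(v)$ is determined by the window of
$\alpha$ at $v$, and we have defined a map from the vertices of $W(p,q,\delta,\ell)$ to $\Sp^2$.

To see that it is a homomorphism, let $v'=v+(a,b)$ with $a,b\in\{1,-1\}$. If $v$ and $v'$ are both
critical, they belong to the same cluster. So in every case there is one sign $\sigma$ such that
$\alpha(v)$ and $\alpha(v')$ are in $C_\sigma$, $\Phi(v)=Q_\sigma(\alpha(v))$ and
$\Phi(v')=Q_\sigma(\alpha(v'))$. As $T_1^aT_2^bz=-(e^{\pi\ii a/p}z_1,e^{\pi\ii b/q}z_2)$, we get from
(\ref{drift}) that
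\begin{displaymath}
|\alpha(v)+\alpha(v')|\leq\frac{\pi}{p_0}+2\delta\leq\lambda.
\end{displaymath}
By (\ref{modulus}), $|\Phi(v)+\Phi(v')|<\eta$.
\end{proof}

Theorem 1 has a relative in the continuous combinatorics of Gao, Jackson, Krohne and Seward
\cite{GJKS}. They map the free part of the $\ZZ^2$-shift continuously to any graph having an odd
closed walk of order two modulo $4$-cycles, which is a combinatorial form of condition (iii) of
Theorem 3 below. Their result rests on freeness, whereas an array may well be constant along its rows,
or along its columns.

\section{Antecedents Yielding Factors of Large Chromatic Number}

Let $D$ be a digraph. For $l\geq0$, let $D_l$ be the digraph whose vertices are the walks
$(x_0,\ldots,x_l)$ of $D$, with an arc from $(x_0,\ldots,x_l)$ to $(x_1,\ldots,x_{l+1})$ for every
walk $(x_0,\ldots,x_{l+1})$. Thus $D_0=D$, and no $D_l$ has a loop. We write $D^{[\ell]}$ for the
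graph underlying $D_{2\ell}$, and we index its vertices as $(x_{-\ell},\ldots,x_\ell)$. The first
lemma is due to Harner and Entringer \cite{HE}, and it was applied to products in \cite{PR}.

\begin{lemma}
For all $n$ and $\ell$ there is an $n'$ such that every digraph $D$ with $\chi(D)\geq n'$ satisfies
$\chi(D^{[\ell]})\geq n$.
\end{lemma}

\begin{proof}
It is enough to show that $\chi(D_l)\leq2^{\chi(D_{l+1})}$ for all $l$. Given a proper colouring of
$D_{l+1}$, assign to each vertex $w$ of $D_l$ the set of colours of the vertices of $D_{l+1}$ that
begin with $w$. An arc from $w$ to $w'$ comes from a vertex $u$ of $D_{l+1}$ that begins with $w$
and ends with $w'$. The colour of $u$ is in the set of $w$. It is not in the set of $w'$, because $u$
has an arc to every vertex of $D_{l+1}$ that begins with $w'$.
\end{proof}

Given digraphs $D$ and $E$, define two binary relations on $A=V(D)\times V(E)$ by
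\begin{displaymath}
\begin{array}{l}
R_1=\{((x,y),(x',y)):(x,x')\textrm{ is an arc of }D,\ y\in V(E)\},\\
R_2=\{((x,y),(x,y')):(y,y')\textrm{ is an arc of }E,\ x\in V(D)\}.
\end{array}
\end{displaymath}
These are the antecedents that go with the consequents $S_1$ and $S_2$ of Section 2.

\begin{lemma}
Let $D$ and $E$ be digraphs in which every vertex has an in-neighbour and an out-neighbour. If some
function $\varphi:A\rightarrow\Sp^3$ satisfies the constraints $(R_1,S_1)$ and $(R_2,S_2)$, then for
every $\ell\geq1$
\begin{displaymath}
D^{[\ell]}\times E^{[\ell]}\rightarrow W(p,q,\delta,\ell).
\end{displaymath}
\end{lemma}

\begin{proof}
Send a pair of walks $({\bf x},{\bf y})$ to the map $(i,j)\mapsto\varphi(x_i,y_j)$ on $\Lambda$.
Every walk of $D$ or $E$ extends to a walk indexed by $\ZZ$. In particular the product has no isolated
vertex, and it suffices to show that the ends of any edge are sent to adjacent windows.

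Let $({\bf x},{\bf y})$ and $({\bf x}',{\bf y}')$ be adjacent. There are walks $(x_i)_{i\in\ZZ}$ in
$D$ and $(y_j)_{j\in\ZZ}$ in $E$, and $a,b\in\{1,-1\}$, such that ${\bf x}$ and ${\bf x}'$ are the
segments of the first walk centred at $0$ and $a$, while ${\bf y}$ and ${\bf y}'$ are the segments of
the second centred at $0$ and $b$. Take $L=\ZZ^2$ and $I=\Lambda\cup((a,b)+\Lambda)$. Attach
$(R_1,S_1)$ to every pair $((i,j),(i+1,j))$ and $(R_2,S_2)$ to every pair $((i,j),(i,j+1))$, and let
$(R,S)$ be the resulting tight conjunctive minor. Its consequent $S$ consists of the restrictions of
arrays to $I$, and its antecedent $R$ contains the restriction of $(i,j)\mapsto(x_i,y_j)$.
Since $\varphi$ satisfies $(R,S)$, some array takes the value $\varphi(x_i,y_j)$ at each
$(i,j)\in I$. The windows of this array at $(0,0)$ and $(a,b)$ are the images of our two vertices.
\end{proof}

We now describe the digraphs to be used. Let $p$ be an odd prime, $m\geq1$ and $0<\varepsilon<1$.
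Choose a finite subset of $\Sp^{2m-1}$ that is invariant under multiplication by $\zeta_p$ and that
meets every open ball of $\Sp^{2m-1}$ of radius $\varepsilon/2$. Let $D(p,m,\varepsilon)$ be the
digraph on this subset with an arc from $x$ to $x'$ whenever $|x'-\zeta_px|<\varepsilon$. It has no
loops, since $|1-\zeta_p|>1$. Each vertex $x$ has the out-neighbour $\zeta_px$ and the in-neighbour
$\zeta_p^{-1}x$.

To bound its chromatic number we use Dold's theorem \cite{D} (see also \cite[Section 6.2]{M}) in the
following form: if a group of prime order acts freely by isometries on $\Sp^d$ and on $\Sp^{d'}$, and
there is an equivariant continuous map $\Sp^d\rightarrow\Sp^{d'}$, then $d\leq d'$.

\begin{lemma}
The chromatic number of $D(p,m,\varepsilon)$ is at least $2m/(p-1)$.
\end{lemma}

\begin{proof}
Take a proper colouring with colours $1,\ldots,c$. Let $O_h$ be the set of points of $\Sp^{2m-1}$ at
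distance less than $\varepsilon/2$ from some vertex of colour $h$. These open sets cover the sphere.
None of them contains both $y$ and $\zeta_py$, since $|y-x|<\varepsilon/2$ and
$|\zeta_py-x'|<\varepsilon/2$ give an arc from $x$ to $x'$. Let $g(y)\in\RR^c$ be the vector of the
distances from $y$ to the complements of $O_1,\ldots,O_c$. Then $g(y)\neq g(\zeta_py)$ for all $y$.
Hence the continuous map
\begin{displaymath}
y\mapsto(g(y),g(\zeta_py),\ldots,g(\zeta_p^{p-1}y))
\end{displaymath}
avoids the diagonal of $(\RR^c)^p$, and it is equivariant when $\ZZ_p$ acts on $(\RR^c)^p$ by cyclic
shifts. Project onto the orthogonal complement of the diagonal and normalize. We obtain an equivariant
map to a sphere of dimension $c(p-1)-1$, on which the action is free because $p$ is prime. By Dold's
theorem $2m-1\leq c(p-1)-1$.
\end{proof}

There is no such obstruction when two different primes act together. This was discovered by Conner
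and Floyd in \cite{CoF}. The next lemma is a form of their construction, and we include its proof.

\begin{lemma}
Let $p$ and $q$ be distinct odd primes and let $m\geq1$. There is a continuous map
$\varphi:\Sp^{2m-1}\times\Sp^{2m-1}\rightarrow\Sp^3$ such that, for all $x$ and $y$,
\begin{displaymath}
\varphi(\zeta_px,y)=T_1\varphi(x,y)\qquad\textrm{ and }\qquad\varphi(x,\zeta_qy)=T_2\varphi(x,y).
\end{displaymath}
\end{lemma}

\begin{proof}
The group $\Gamma=\ZZ_p\times\ZZ_q$ acts on $\Sp^3$ through $T_1$ and $T_2$. We first construct a
null-homotopic equivariant map $F:\Sp^3\rightarrow\Sp^3$. As $p$ and $q$ are coprime, there are
integers $s\equiv1\pmod p$ and $s'\equiv1\pmod q$ with $s+s'=1$. Write a point of $\Sp^3$ as
$z=(u\cos\theta,w\sin\theta)$, where $|u|=|w|=1$ and $0\leq\theta\leq\pi/2$, and put
\begin{displaymath}
F(z)=\left\{\begin{array}{ll}
(u^s\,|\cos3\theta|,\ w\,|\sin3\theta|)&\textrm{ if }0\leq\theta\leq\pi/6,\\
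(u\,|\cos3\theta|,\ w\,|\sin3\theta|)&\textrm{ if }\pi/6\leq\theta\leq\pi/3,\\
(u\,|\cos3\theta|,\ w^{s'}|\sin3\theta|)&\textrm{ if }\pi/3\leq\theta\leq\pi/2.
\end{array}\right.
\end{displaymath}
Wherever $u$ or $w$ is undefined, or its exponent changes, the factor that multiplies it vanishes.
So $F$ is well defined and continuous. It commutes with $T_1$ and $T_2$ by the choice of $s$ and $s'$.
The preimage of the open set $\{z:z_1z_2\neq0\}$ is the union of the interiors of the three zones, and
on them $F$ is given, in the coordinates $(\theta,u,w)$, by
\begin{displaymath}
(3\theta,u^s,w),\qquad(\pi-3\theta,u,w),\qquad(3\theta-\pi,u,w^{s'}).
\end{displaymath}
Hence the degree of $F$ is $s-1+s'=0$, and $F$ is null-homotopic by Hopf's degree theorem.

Triangulate the first copy of $\Sp^{2m-1}$ as a join of $m$ polygons with $p$ sides, and the second as
a join of $m$ polygons with $q$ sides. Their product is then a finite cell complex whose cells are
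permuted freely by $\Gamma$. An equivariant map to $\Sp^3$ is defined on its vertices by choosing one
value for each orbit. Suppose that $\varphi_d$ is an equivariant continuous map on the $d$-skeleton.
Then $F\circ\varphi_d$ is equivariant and null-homotopic, so it extends over any $(d+1)$-cell.
Extend it over one cell of each orbit, and carry the extension to the other cells by the action.
This gives an equivariant continuous map on the $(d+1)$-skeleton, and after finitely many steps we
arrive at $\varphi$.
\end{proof}

\begin{theorem}
Let $0<\eta<1$, and let $n$ and $r$ be positive integers. There are graphs $G_1,\ldots,G_r$, each of
chromatic number at least $n$, such that $G_i\times G_j\rightarrow\Bor(\eta)$ whenever $i\neq j$.
\end{theorem}

\begin{proof}
The parameters are chosen in the following order. Take $p_0$ from Theorem 1 and distinct odd primes
$p_1,\ldots,p_r\geq p_0$, and let $\ell$ be the largest of them. By Theorem 1 there is one $\delta>0$
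such that $W(p_i,p_j,\delta,\ell)\rightarrow\Bor(\eta)$ for all $i<j$. Let $n'$ be given by Lemma 1 for
$n$ and $\ell$, and choose $m$ with $2m/(\ell-1)\geq n'$. For $i<j$ let $\varphi_{ij}$ be the map of
Lemma 4 for $p_i$, $p_j$ and $m$. Finally, by uniform continuity, choose $0<\varepsilon<1$ so that
moving one argument of any $\varphi_{ij}$ by less than $\varepsilon$ moves its value by at most $\delta$.

Put $G_i=D(p_i,m,\varepsilon)^{[\ell]}$. By Lemmas 3 and 1, $\chi(G_i)\geq n$. Let $i<j$. If $(x,x')$ is
an arc of $D(p_i,m,\varepsilon)$, then for every $y$
\begin{displaymath}
|\varphi_{ij}(x',y)-T_1\varphi_{ij}(x,y)|=|\varphi_{ij}(x',y)-\varphi_{ij}(\zeta_{p_i}x,y)|\leq\delta.
\end{displaymath}
So the restriction of $\varphi_{ij}$ to pairs of vertices satisfies $(R_1,S_1)$, and in the same way it
satisfies $(R_2,S_2)$. By Lemma 2,
\begin{displaymath}
G_i\times G_j\rightarrow W(p_i,p_j,\delta,\ell)\rightarrow\Bor(\eta).\qedhere
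\end{displaymath}
\end{proof}

For small $\eta$ the graph $\Bor(\eta)$ is $4$-colourable, as will be seen in Section 5. Theorem 2 thus
extends the theorem of Raanes \cite{R}, by replacing $K_4$ with targets of arbitrarily large odd girth,
and two factors with any number of them taken in pairs.

\section{Graphs Characterized by the Weak Hedetniemi Property}

For a graph $K$, let $X(K)$ be the set of pairs $(A,B)$ of non-empty sets of vertices such that every
vertex of $A$ is adjacent to every vertex of $B$. It is ordered by inclusion in each coordinate, and it
carries the involution $\nu(A,B)=(B,A)$. Its order complex $|X(K)|$, often denoted
$\mathrm{Hom}(K_2,K)$, is the version of the \emph{box complex} of $K$ that we shall use
(see \cite{M}, \cite{ST}). A continuous map $g:\Sp^d\rightarrow|X(K)|$ is \emph{antipodal} if
$g(-w)=\nu g(w)$ for all $w$. The largest $d$ for which such a map exists is the \emph{coindex} of the
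complex.

Three standard facts on finite ordered sets will be needed (see \cite[Section 1]{Q}). Order-preserving
maps induce continuous maps of order complexes. Two order-preserving maps of which one is pointwise
below the other induce homotopic maps. The two projections identify $|X\times Y|$ with $|X|\times|Y|$.

We write $N(c)$ for the set of neighbours of a vertex $c$, and $t(K)$ for the least number of sets
$N(c)$ needed to cover the non-isolated vertices of $K$. Note that $t(K)\leq|V(K)|$, and that
$t(K)\geq2$ if $K$ has an edge.

\begin{lemma}
If $G$ is connected and not bipartite, then $|X(G)|$ is path connected, and there is an antipodal map
$\Sp^1\rightarrow|X(G)|$.
\end{lemma}

\begin{proof}
Each element of $X(G)$ lies above a minimal one, and the minimal elements $(\{u\},\{u'\})$ correspond to
the edges $\{(u,0),(u',1)\}$ of $G\times K_2$. If two such edges share a vertex, then the corresponding
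elements have a common upper bound. Since $G\times K_2$ is connected, so is $|X(G)|$. A path from a
point to its image under $\nu$, followed by the image of this path, is an antipodal map of the circle.
\end{proof}

\begin{lemma}
For a non-isolated vertex $c$ of $K$, let $Y_c=\{(A,B)\in X(K):A\subseteq N(c)\}$. Then $|Y_c|$ is
contractible.
\end{lemma}

\begin{proof}
The four terms of
\begin{displaymath}
(A,B)\leq(A,B\cup\{c\})\geq(A,\{c\})\leq(N(c),\{c\})
\end{displaymath}
define order-preserving maps of $Y_c$ to itself. The first is the identity and the last is constant.
\end{proof}

\begin{theorem}
For a graph $K$ with at least one edge, the five statements below are equivalent:
\begin{itemize}
\item[(i)] $K$ does not have the weak Hedetniemi property;
\item[(ii)] $G\times H\rightarrow K$ for some graphs $G$ and $H$ of chromatic number greater than $2t(K)$;
\item[(iii)] there is an antipodal map $\Sp^2\rightarrow|X(K)|$;
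\item[(iv)] $\Bor(\eta)\rightarrow K$ for some $\eta$ with $0<\eta<1$;
\item[(v)] for all $n$ and $r$ there are $r$ graphs of chromatic number at least $n$ such that the
product of any two of them has a homomorphism to $K$.
\end{itemize}
\end{theorem}

\begin{proof}
The implications $(v)\Rightarrow(i)$ and $(i)\Rightarrow(ii)$ hold by definition, and
$(iv)\Rightarrow(v)$ follows from Theorem 2.

$(ii)\Rightarrow(iii)$: Let $f:G\times H\rightarrow K$ be a homomorphism. Passing to components of
largest chromatic number, we may assume that $G$ and $H$ are connected. Neither is bipartite. The formula
\begin{displaymath}
((A,B),(A',B'))\mapsto(f[A\times A'],f[B\times B'])
\end{displaymath}
defines an order-preserving map $X(G)\times X(H)\rightarrow X(K)$. It induces a continuous map
$\hat f:|X(G)|\times|X(H)|\rightarrow|X(K)|$ with $\hat f(\nu x,\nu y)=\nu\hat f(x,y)$.

\emph{Claim 3.} There is an antipodal map $\gamma:\Sp^1\rightarrow|X(G)|$ such that the loop
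$w\mapsto\hat f(\gamma(w),y)$ is null-homotopic for every $y\in|X(H)|$.

{\sl Proof of Claim 3.} Fix an edge $vv'$ of $H$. For each vertex $u$ of $G$, the vertex $(u,v)$ is not
isolated in $G\times H$, so $f(u,v)$ is not isolated in $K$. Therefore $V(G)$ is covered by $t(K)$ sets
of the form $\{u:f(u,v)\in N(c)\}$. As $\chi(G)>2t(K)$, these cannot all induce bipartite subgraphs.
So there are a vertex $c$ of $K$ and an odd cycle $C$ of $G$ such that $f(u,v)\in N(c)$ for all vertices
$u$ of $C$. By Lemma 5 there is an antipodal map $\gamma$ from $\Sp^1$ to $|X(C)|\subseteq|X(G)|$.
For $y_0=(\{v\},\{v'\})$, the map $x\mapsto\hat f(x,y_0)$ sends $|X(C)|$ into $|Y_c|$. By Lemma 6 the
loop $w\mapsto\hat f(\gamma(w),y_0)$ is null-homotopic. Since $|X(H)|$ is path connected by Lemma 5, the
same is true with any $y$ in place of $y_0$. This proves Claim 3.

Exchanging $G$ and $H$, we obtain an antipodal map $\gamma':\Sp^1\rightarrow|X(H)|$ such that
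$w\mapsto\hat f(x,\gamma'(w))$ is null-homotopic for every $x\in|X(G)|$. The map
$(w,w')\mapsto\hat f(\gamma(w),\gamma'(w'))$ of the torus $\Sp^1\times\Sp^1$ thus sends both generators
of the fundamental group to the identity. Hence the loop
\begin{displaymath}
g(w)=\hat f(\gamma(w),\gamma'(w))
\end{displaymath}
is null-homotopic, and it is also antipodal. Regard $\Sp^1$ as the equator of $\Sp^2$, extend $g$ over
the upper hemisphere, and define it on the lower one by $g(-w)=\nu g(w)$. This gives $(iii)$.

$(iii)\Rightarrow(iv)$: This is known (see \cite{ST}), and the argument is short. Let
$g:\Sp^2\rightarrow|X(K)|$ be antipodal. The open stars of the elements of $X(K)$ cover $|X(K)|$. By
Lebesgue's number lemma there is an $\eta$ with $0<\eta<1$ such that, for every $w$, the image under $g$
of the open ball with centre $w$ and radius $\eta$ lies in the open star of some element $(A_w,B_w)$.
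Send $w$ to any vertex of $A_w$. If $|w+w'|<\eta$, then the point $g(-w')=\nu g(w')$ lies in the open
stars of both $(A_w,B_w)$ and $(B_{w'},A_{w'})$. These two elements are therefore comparable, so that
$A_w\subseteq B_{w'}$ or $A_{w'}\subseteq B_w$. In both cases every vertex of $A_w$ is adjacent to every
vertex of $A_{w'}$.
\end{proof}

Theorem 3 leaves two possibilities for a graph $K$ with an edge. If its box complex has coindex at most
$1$, then every product that maps to $K$ has a factor of chromatic number at most $2t(K)$, and so at most
$2|V(K)|$. Otherwise there is no bound at all. The use of loops in a torus to prove $(ii)\Rightarrow(iii)$
comes from the treatment of multiplicative graphs in \cite{W1} and \cite{TW}, which goes back to
\cite{ES}. Matsushita \cite{Ma} and Wrochna \cite{W2} proved that the box complex of a multiplicative
graph is multiplicative as a space with an involution. Theorem 3 gives a necessary condition of a more
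concrete kind: that complex has coindex at most $1$.

This condition is not sufficient for multiplicativity itself, which we do not characterize. For instance,
the product of the triangle with the Gr\"otzsch graph is $3$-colourable, so it has the weak Hedetniemi
property, but neither of its two factors maps to it.

\section{Kneser Graphs and Multiple Colourings}

In this section we apply Theorem 3 to a family in which the two properties turn out to coincide. For
$k\geq1$ and $m\geq2k$, the \emph{Kneser graph} $K(m,k)$ has the $k$-element subsets of $\{1,\ldots,m\}$
as its vertices, two of them being adjacent when they are disjoint. Recall that it is
$(m-2k+2)$-colourable.

Two published results will be used. The first is Gale's lemma \cite{G} (see also \cite[Section 3.5]{M}):
for every $k\geq1$ there are $2k+2$ points on $\Sp^2$ such that each open hemisphere contains at least $k$
of them. The second is Wrochna's theorem \cite{W1} that every graph with no $4$-cycle as a subgraph is
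multiplicative.

\begin{theorem}
For $k\geq1$ and $m\geq2k$, the three statements below are equivalent:
\begin{itemize}
\item[(i)] $K(m,k)$ is multiplicative;
\item[(ii)] $K(m,k)$ has the weak Hedetniemi property;
\item[(iii)] $m\leq2k+1$.
\end{itemize}
\end{theorem}

\begin{proof}
The implication $(i)\Rightarrow(ii)$ was noted in Section 1.

$(ii)\Rightarrow(iii)$: Suppose that $m\geq2k+2$, and let $a_1,\ldots,a_{2k+2}$ be the points given by
Gale's lemma. The $k$-th largest of the inner products $\langle w,a_i\rangle$ is a positive continuous
function of $w\in\Sp^2$, so it is at least some $\eta$ with $0<\eta<1$. Assign to $w$ a set of $k$
indices $i$ for which $\langle w,a_i\rangle\geq\eta$. If the sets of $w$ and $w'$ have a common element
$i$, then $|w+w'|\geq\langle w+w',a_i\rangle\geq2\eta$. Hence $\Bor(\eta)\rightarrow K(m,k)$, and by
Theorem 3 the weak Hedetniemi property fails.

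$(iii)\Rightarrow(i)$: The union of two distinct $k$-element sets has at least $k+1$ elements. If
$m\leq2k+1$, they therefore have at most one common neighbour. So $K(m,k)$ has no $4$-cycle, and
Wrochna's theorem applies.
\end{proof}

Tardif and Zhu \cite{TZ} measured the non-multiplicativity of a graph $K$ by its \emph{level}, the
supremum of the sizes of families of graphs that do not map to $K$ although their pairwise products do.
They found Kneser graphs of arbitrarily high level. By Theorem 4 and condition $(v)$ of Theorem 3, every
single Kneser graph with $m\geq2k+2$ has infinite level. So does every graph whose box complex has
coindex at least $2$. By \cite{ST}, this includes the Schrijver graphs of chromatic number at least $4$
and the generalized Mycielskians of odd cycles, among which are the odd wheels and the Gr\"otzsch graph.

The \emph{$k$-fold chromatic number} $\chi_k(G)$ of a graph with an edge is the least $m$ such that
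$G\rightarrow K(m,k)$. The corresponding version of the function of Poljak and R\"odl can now be computed.

\begin{theorem}
For all $k\geq1$ and $n\geq4$,
\begin{displaymath}
\min\{\chi_k(G\times H):\chi(G)\geq n\textrm{ and }\chi(H)\geq n\}=2k+2.
\end{displaymath}
\end{theorem}

\begin{proof}
By Theorem 4 the graph $K(2k+2,k)$ does not have the weak Hedetniemi property, so the minimum is at most
$2k+2$. If $\chi_k(G\times H)\leq2k+1$, then by the same theorem one of $G$ and $H$ maps to $K(2k+1,k)$,
and it is therefore $3$-colourable.
\end{proof}

For $k=1$ this is the result of \cite{ES} and \cite{R}. It should be compared with Zhu's theorem in
\cite{Z1}, according to which Hedetniemi's identity is true for the fractional chromatic number
$\lim_{k\rightarrow\infty}\chi_k/k$. Since $\chi_k\geq\chi$, Theorem 5 shows that for each fixed $k$ the
identity fails for $\chi_k$, and that it fails by an unbounded amount.

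\end{document}
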